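\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm,fullpage}

\newcommand{\ENP}{\mathsf{E}^{\mathsf{NP}}}
\newcommand{\NTIME}{\mathsf{NTIME}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ENC}{\mathrm{ENC}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ex}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Lower Bounds Against Branching Programs That Read Their Input Many Times:\\ Taking $\#$SAT Algorithms Past the Logarithmic Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Time-space lower bounds for decision problems on branching programs have long stopped at programs that read each part of the input polylogarithmically many times. The bounds reach $k=O(\log N)$ for read-$k$ programs, and time about $n\log^2 n$ for general programs on $n$ long words.

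We pass both limits for a language in $\ENP$. For every $0<\eps\le 1/2$ there are $c>0$ and $L\in\ENP$ such that, with $k=2^{\lfloor c\sqrt{\log N}\rfloor}$, the following hold for infinitely many input lengths $N$.
\begin{itemize}
\item $L$ has no general (non-oblivious, even nondeterministic) branching program of size $2^{N^{1-\eps}}$ that sees its input as $n$ words of $\lceil N^\eps\rceil$ bits and runs in time $kn$.
\item $L$ has no nondeterministic Boolean read-$k$ branching program of size $2^{N^{1-\eps}}$.
\item $L$ is not a $k$-sparse symmetric function of $2^{N^{1-\eps}}$ deterministic programs of either kind.
\end{itemize}
The proofs combine a $\#$SAT algorithm for these programs, which we develop from scratch, with the reduction that Vyas and Williams introduced for sparse symmetric functions of circuits.
\end{abstract}

\section{Introduction}

A satisfiability algorithm that slightly beats exhaustive search on a circuit class yields a lower bound against that class \cite{Wil13,Wil14,MW18}. Vyas and Williams \cite{VW20} asked how much more follows when the algorithm can count. Call a symmetric function \emph{$k$-sparse} if it equals $1$ on at most $k$ Hamming weights.

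\begin{theorem}[\cite{VW20}, Informal]
Let $\mathcal C$ be closed under negation and $\mathrm{AND}_2$ and contain parity. A nontrivial $\#$SAT algorithm for $\mathcal C$ implies lower bounds against $f\circ\mathcal C$ for every $O(1)$-sparse symmetric $f$.
\end{theorem}

They conjectured the same for all symmetric $f$, and Chen and Ren \cite{CR20} soon handled majority. The argument of \cite{VW20} uses one property of the top gate: the complement of the circuit is the support of a nonnegative sum whose values are not too large. Nondeterministic computations have such a description too. So the argument can be aimed at one of the oldest barriers in the area, provided that there is a counting algorithm to go with it.

\paragraph{How often may a program read its input?}
Branching programs model time and space together. Time is the number of queries, and space is the logarithm of the number of nodes. Exponential size lower bounds are known for syntactic read-$k$ programs with $k$ up to a small multiple of $\log N$ \cite{Oko93,BRS93}. For general programs, a long line of work \cite{BJS01,Ajt05,BSSV03} gave superlinear time bounds in small space. When the $n$ input words are long enough, Beame and Vee \cite{BV02} reached time $\Omega(n\log^2n)$. This is also the bound of Babai, Nisan and Szegedy \cite{BNS92} for oblivious programs.

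These proofs stop for the same reason. They split the program into functions that each miss a block of the input, and the tools for analyzing $h$ such functions lose a factor exponential in $h$. The satisfiability algorithm of \cite{NST20} for read-$k$ programs likewise has savings exponentially small in $k$. As far as we know, it has been open whether every language in $\ENP$ has polynomial-size read-$(\log^2N)$ programs.

\subsection{Lower Bounds Far Beyond Logarithmically Many Reads}

For integers $C,h\ge1$, write
\[
E_C(h)=2^{\,C(1+\lceil\log h\rceil)^2}.
\]
Our bounds lose this quasi-polynomial factor in place of an exponential one.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $k=k(N)\ge1$ be an integer computable in time $\poly(N)$, and suppose that $E:=E_C(k)\le\sqrt N$ for all large $N$. Then there is a language $L\in\ENP$ such that, for infinitely many $N$, none of the following computes $L$ on $N$-bit inputs:
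\begin{enumerate}
\item a nondeterministic $2^b$-way branching program of size at most $2^{N/E}$ and time at most $k\lceil N/b\rceil$, for any word length $b$ with $E\le b\le N/E$;
\item a nondeterministic Boolean read-$k$ branching program of size at most $2^{N/E}$;
\item a $k$-sparse symmetric function of at most $2^{N/E}$ deterministic programs, each as in item 1 or item 2.
\end{enumerate}
\end{theorem}

Taking $k=2^{\lfloor c\sqrt{\log N}\rfloor}$ with a small $c$ gives the statement in the abstract. To exclude time $n\log^aN$ for a fixed $a$, words of $2^{O((\log\log N)^2)}$ bits are already enough. The algorithm behind the theorem is the following.

\begin{theorem}\label{thm:sat}
With $C$ and $E\le\sqrt N$ as above, the accepted inputs of a deterministic program as in item 1 or item 2 can be counted deterministically in time $O(2^{N-N/E})$.
\end{theorem}

Say that a function \emph{ignores} a set of variables if it does not depend on them. Both theorems rest on a way to sum a product of many functions that ignore different blocks.

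\begin{theorem}\label{thm:count}
Let $B_1,\ldots,B_h$ be disjoint sets of $s\ge1$ variables each, out of $m$ variables. Let $u_i:\{0,1\}^m\to\{0,1\}$ ignore $B_i$ and be given by its table of size $2^{m-s}$. Then $\sum_z\prod_{i=1}^hu_i(z)$ can be computed deterministically in time $2^{\,m-\lfloor s/E_{64}(h)\rfloor}\cdot\poly(m)$.
\end{theorem}

This is the problem of counting hypercliques. For fixed $h$, brute force for hypercliques was recently beaten in several works \cite{Fis26,ALPPW26,CIMY26,Rect26}, following the algorithm of Alman and Vassilevska Williams for thin matrix products \cite{AV26}. We need $h$ to grow, and the savings in \cite{ALPPW26} decay doubly exponentially. We therefore prove Theorem~\ref{thm:count} in full. We use it as a tool and do not claim that its dependence on $h$ is the best possible or the best known.

\paragraph{What is not proved.}
We do not settle the conjecture of \cite{VW20} for dense symmetric functions. Our hard language lies in $\ENP$ and is hard infinitely often, whereas the classical bounds above are for explicit functions. Item 1 needs words of at least $E$ bits, so it gives nothing new for general programs that read one bit, or $O(\log N)$ bits, at a time.

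\subsection{Intuition}

Cutting a computation into $O(k)$ segments writes a program as a moderately long sum of products of $O(k)$ functions, each reading a small fraction of the input. This step is classical \cite{BRS93,BJS01}. Theorem~\ref{thm:count} then sums each product quickly.

To prove Theorem~\ref{thm:count}, we set aside a small block $W$ and keep one extra factor that ignores $W$. We merge the other factors in pairs. Given a pair $a,b$, expand over the value of $W$:
\[
ab=\sum_{e}a|_{W=e}\cdot\big([W=e]\,b\big).
\]
Each left factor now ignores $W$, but there are $2^{|W|}$ terms, which is too many.

The main step shortens such an inner product, at the price of adding a few single functions that each ignore a new block. We superpose the inner products for all values of a block $Z$ in two tables, using a different set of frequencies for each value. The product of the two tables does not depend on $Z$. Averaging it over a small cell returns the inner product we want, plus interference from the other values of $Z$. The interference has only low frequencies, so it is itself a shorter inner product. The pattern of a long inner product plus a cheap correction goes back to Sch\"onhage's identity \cite{Sch81}, which also drives \cite{AV26}. The frequencies come from a design in the style of \cite{NW94}, used as in matching vector codes with bounded inner products \cite{DGY11}.

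After $h\cdot\mathrm{polylog}(h)$ rounds, few terms remain. In each term the pair has become one function, possibly times a function that ignores $W$ and can join the extra factor. Halving the number of factors thus shrinks the blocks by $\poly(h)$. Doing so $\log h$ times accounts for $E_{64}(h)$.

For the lower bound we follow \cite{VW20}. Counting does not tell us how many inputs a nondeterministic program accepts, but it estimates this number within a bounded multiplicative factor. Their reduction to independent set creates a gap larger than that factor.

\section{Preliminaries and Organization}

Logarithms are to base $2$, and $[P]$ is $1$ if $P$ holds and $0$ otherwise. Circuits have fan-in two. Algorithms run on a random access machine; for nondeterministic time this differs from Turing machines by a polylogarithmic factor \cite{GS89}, which will not matter. We write $L_N$ for the characteristic function of $L$ on $\{0,1\}^N$.

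\paragraph{Branching Programs.}
Split $x\in\{0,1\}^N$ into $\lceil N/b\rceil$ consecutive words of $b$ bits, the last possibly shorter.

\begin{definition}
A \emph{nondeterministic $2^b$-way branching program} is a directed acyclic graph with a start node and an accept node. Each edge is unlabelled or carries a test ``word $i$ equals $a$''. The program accepts $x$ if some path from start to accept is \emph{consistent} with $x$, meaning that $x$ passes all its tests. The \emph{size} is the number of nodes. The \emph{time} is at most $T$ if every accepted input has such a path with at most $T$ tests.

The program is \emph{deterministic} if the accept node is a sink and every non-sink node tests one word, with exactly one outgoing edge per value and no others. It is \emph{Boolean} if $b=1$. A Boolean program is \emph{read-$k$} if no path from start to accept, consistent or not, tests a variable more than $k$ times.
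\end{definition}

All our models reduce to the following one.

\begin{definition}
An \emph{$(h,\lambda)$-sum} on $N$ variables is an expression
\[
F(x)=\sum_{i=1}^{I}\eps_i\prod_{j=1}^hg_{ij}(x),\qquad I\le2^\lambda,\quad \eps_i\in\{-1,1\},
\]
where each $g_{ij}$ is a Boolean circuit of size at most $2^\lambda$ that reads at most $N/16$ variables. Constant circuits are allowed. We say that $F$ \emph{represents} a Boolean function $f$ if $f(x)=1$ exactly when $F(x)\ne0$.
\end{definition}

\subsection{Tools for Lower Bounds}

\begin{lemma}[\cite{Zak83}]\label{lem:hier}
There is a unary language in $\NTIME[2^n]\setminus\NTIME[2^n/n]$.
\end{lemma}

\begin{lemma}[\cite{BSV14}]\label{lem:pcp}
Every $U\in\NTIME[2^n]$ has a $\poly(n)$-time verifier that uses $n_1$ random bits, where $n\le n_1\le n+O(\log n)$, and has oracle access to a proof $\{0,1\}^{n_1}\to\{0,1\}$. For inputs in $U$, some proof is always accepted. For inputs outside $U$, every proof is rejected with probability at least $1/2$.
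\end{lemma}

\begin{lemma}[\cite{Gol11}, Corollary C.5]\label{lem:hit}
A $\poly(n_1,\log g)$-time algorithm maps a seed of $n_1+O(\log g)$ bits to $O(\log g)$ strings in $\{0,1\}^{n_1}$. For every set of density at least $1/2$, at least a $1-1/g$ fraction of the seeds produce a string in the set.
\end{lemma}

The next lemma combines a PCP of proximity \cite{CW19}, serial repetition and the FGLSS reduction. In it, $\ENC$ is a fixed, efficiently computable linear code, so each bit $\ENC_i(x)$ is a parity of bits of $x$.

\begin{lemma}[\cite{VW20}, Lemma 3.1]\label{lem:is}
Given a circuit $D$ with $m$ inputs and size $m'>m$, and an integer $K\geq 1$, one can compute in time $\poly(m',2^K)$ a graph $G$, an integer $\kappa\ge1$, and a set $S_v\subseteq[O(m)]\times\{0,1\}$ for each vertex $v$, with the following properties. Call $v$ \emph{blocked at $x$} if $\ENC_i(x)\ne a$ for some $(i,a)\in S_v$.
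\begin{itemize}
\item If $D(x)=0$, there is an independent set of $\kappa$ vertices not blocked at $x$. It can be found from $x$ in time $\poly(m',2^K)$.
\item If $D(x)=1$, every independent set of vertices not blocked at $x$ has size at most $\kappa/2^K$.
\end{itemize}
\end{lemma}

Here $\kappa$ is the number of constraints to which the FGLSS reduction is applied.

\subsection{Organization}
Section~\ref{sec:count} proves Theorem~\ref{thm:count}. Section~\ref{sec:main} derives a lower bound against $(h,\lambda)$-sums. Section~\ref{sec:bp} applies it to branching programs and proves Theorem~\ref{thm:sat}. Section~\ref{sec:sparse} adds a sparse symmetric gate on top.

\section{From Many Factors to Two}\label{sec:count}

In this section, functions map $\{0,1\}^m$ to a commutative ring $\A$ in which $2$ is invertible. Fix an integer $r\ge1$, a power of two $q\ge64$, and $\omega\in\A$ with $\omega^{q/2}=-1$. Then
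\begin{equation}\label{eq:orth}
\sum_{x\in\Z_q}\omega^{\nu x}=0\qquad\text{whenever }\nu\not\equiv0\pmod q.
\end{equation}
Indeed, if $\nu=2^a\nu'$ with $\nu'$ odd, replacing $x$ by $x+q/2^{a+1}$ negates the sum. Put
\[
t=rq/64,\qquad p=512\,rq\log q.
\]

\subsection{Shortening an Inner Product}

\begin{lemma}\label{lem:short}
Let $X,Y,Z$ be disjoint sets of $p,p,t$ variables. Suppose that $a_1,\ldots,a_D$ ignore $Y$ and $b_1,\ldots,b_D$ ignore $X$. Then
\[
\sum_{e=1}^Da_eb_e=\sum_{i=1}^{q^{2r}}g_i\circ\pi_i+\sum_{f=1}^{D'}a'_fb'_f,\qquad D'\le D/2^r+q^{2r},
\]
where:
\begin{enumerate}
\item Each $g_i$ ignores $Z$. Each $\pi_i$ is a permutation of $\{0,1\}^m$ that changes only $X\cup Y$, with the new values depending only on $X\cup Y\cup Z$.
\item Any set disjoint from $X\cup Y\cup Z$ that all the $a_e$ ignore is also ignored by all the $a'_f$. The same holds for the $b_e$ and the $b'_f$.
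\item Suppose that the $a_e$ ignore such a set of size $2t$, and so do the $b_e$, and that their tables omit these sets. After $2^{10rq}\poly(m)$ steps of preprocessing, the tables of all $g_i,a'_f,b'_f$ can be computed with $(D+1)q^{5r}2^{m-t}\poly(m)$ operations, and each $\pi_i^{\pm1}$ can be evaluated with $\poly(m)$ operations.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{The frequencies.}
Consider words $v:[r]\times[q]\to[512]$. The fraction of words that agree with a given word in at least $t$ positions is at most $\binom{rq}{t}512^{-t}\le(e/8)^t<2^{-t}$. So a greedy search, in time $2^{10rq}\poly(m)$, finds words $v_j$ for $j\in\{0,1\}^t$ such that any two agree in fewer than $t$ positions.

Identify the assignments to $X$, and also those to $Y$, with the group $\mathcal P=\Z_q^{[r]\times[q]\times[512]}$. For $x\in\Z_q^r$, let $d_j(x)\in\mathcal P$ have entry $x_i$ at each position $(i,l,v_j(i,l))$ and entry $0$ elsewhere. For $\alpha\in\{0,\ldots,q-1\}^r$, define a character of $\mathcal P$ by
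\[
\chi_{j,\alpha}(P)=\prod_{i=1}^r\prod_{l=1}^{\alpha_i}\omega^{P(i,l,v_j(i,l))}.
\]
Define sets of high and low frequencies:
\[
\mathcal H=\{q/2,\ldots,q-1\}^r,\qquad
\mathcal L=\Big\{\nu\in\{0,\ldots,q-1\}^r:\ \textstyle\sum_i\nu_i\le t\Big\}.
\]
They are disjoint. We have $\chi_{j',\alpha}(d_j(x))=\omega^{\nu\cdot x}$, where $\nu_i$ counts the $l\le\alpha_i$ with $v_{j'}(i,l)=v_j(i,l)$. Therefore
\begin{equation}\label{eq:freq}
\nu=\alpha\ \text{ if } j'=j,\qquad\text{and}\qquad \nu\in\mathcal L\ \text{ if } j'\ne j.
\end{equation}
Also $|\mathcal L|\le\binom{t+r}{r}\le(e(q/64+1))^r\le(q/8)^r$, so
\begin{equation}\label{eq:ratio}
q^r|\mathcal L|\le|\mathcal H|^2/2^r.
\end{equation}

\textbf{The superposition.}
Split the $D$ terms into $\lceil D/|\mathcal H|^2\rceil$ groups of $|\mathcal H|^2$ terms, padding with zeros. Fix a group and index its terms by $(\alpha,\beta)\in\mathcal H^2$. We suppress the variables outside $X\cup Y\cup Z$, which stay fixed in what follows. Write $a_{\alpha\beta}(j,\xi)$ for the value at $Z=j$, $X=\xi$, and $b_{\alpha\beta}(j,\eta)$ for the value at $Z=j$, $Y=\eta$. For $P,Q\in\mathcal P$ and $x,y\in\Z_q^r$, let
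\begin{align*}
A(P,Q,x)&=\sum_{j'}\sum_{\alpha,\beta\in\mathcal H}a_{\alpha\beta}\big(j',P-d_{j'}(x)\big)\,\chi_{j',\beta}(P)^{-1}\,\chi_{j',\alpha}(Q),\\
B(P,Q,y)&=\sum_{j'}\sum_{\alpha,\beta\in\mathcal H}b_{\alpha\beta}\big(j',Q-d_{j'}(y)\big)\,\chi_{j',\beta}(P)\,\chi_{j',\alpha}(Q)^{-1}.
\end{align*}
Neither table has $Z$ as an argument.

Now fix an input $(X,Y,Z)=(\xi,\eta,j)$, and substitute $P=\xi+d_j(x)$ and $Q=\eta+d_j(y)$. As functions of $(x,y)$, write $A=A^0+A^1$ and $B=B^0+B^1$, where $A^0$ and $B^0$ collect the summands with $j'=j$. By \eqref{eq:freq},
\begin{align*}
A^0(x,y)&=\sum_{\alpha,\beta}a_{\alpha\beta}(j,\xi)\,\chi_{j,\beta}(\xi)^{-1}\chi_{j,\alpha}(\eta)\;\omega^{\alpha\cdot y-\beta\cdot x},\\
B^0(x,y)&=\sum_{\alpha,\beta}b_{\alpha\beta}(j,\eta)\,\chi_{j,\beta}(\xi)\,\chi_{j,\alpha}(\eta)^{-1}\;\omega^{\beta\cdot x-\alpha\cdot y}.
\end{align*}
A summand of $A^1$ depends on $y$ only through $\chi_{j',\alpha}(Q)$ with $j'\ne j$. So for fixed $x$, the function $A^1$ is a linear combination of the functions $\omega^{\nu\cdot y}$ with $\nu\in\mathcal L$. In the same way, for fixed $y$, the function $B^1$ is a linear combination of the functions $\omega^{\nu\cdot x}$ with $\nu\in\mathcal L$.

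\textbf{Averaging.}
Let $\Ex$ denote the average over the indicated variables in $\Z_q^r$. By \eqref{eq:orth},
\[
\Ex_{x,y}[A^0B^0]=\sum_{\alpha,\beta}a_{\alpha\beta}(j,\xi)\,b_{\alpha\beta}(j,\eta).
\]
Since $\mathcal H\cap\mathcal L=\emptyset$, averaging over $x$ kills $A^0B^1$, and averaging over $y$ kills $A^1B^0$. Expanding $A^1$ in its frequencies now gives
\begin{equation}\label{eq:identity}
\sum_{\alpha,\beta}a_{\alpha\beta}b_{\alpha\beta}
=\Ex_{x,y}[AB]+\sum_{x\in\Z_q^r}\sum_{\nu\in\mathcal L}
\Big(-q^{-r}\Ex_y\big[\omega^{-\nu\cdot y}A^1(x,y)\big]\Big)\Big(\Ex_y\big[\omega^{\nu\cdot y}B^1(x,y)\big]\Big).
\end{equation}

Add \eqref{eq:identity} over the groups. For each pair $(x,y)$, define
\[
g_{x,y}(P,Q,j)=q^{-2r}\sum_{\text{groups}}A(P,Q,x)B(P,Q,y),\qquad
\pi_{x,y}(\xi,\eta,j)=\big(\xi+d_j(x),\ \eta+d_j(y),\ j\big).
\]
These satisfy item 1. The two bracketed factors in \eqref{eq:identity} are the $a'_f$ and the $b'_f$. By \eqref{eq:ratio}, there are at most $\lceil D/|\mathcal H|^2\rceil\cdot|\mathcal H|^2/2^r\le D/2^r+q^{2r}$ such pairs.

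Each $a'_f$ is a linear combination of values of the $a_e$ at the same setting of the suppressed variables, and the coefficients do not involve those variables. The same is true of each $b'_f$. This proves item 2.

\textbf{Running time.}
For each group, $A$ and $B$ have $q^r2^{m-3t}$ entries, since they omit $Z$ and a further $2t$ variables. Each entry is a sum of $2^t|\mathcal H|^2$ terms. The functions $g_{x,y}$ have $q^{2r}2^{m-t}$ entries in all, each a sum of at most $D$ products of stored entries. Each $a'_f$ and $b'_f$ has $2^{m-2t}$ entries, and an entry takes $q^{3r}\poly(m)$ operations using $A^1=A-A^0$ or $B^1=B-B^0$. All three costs are within the bound of item 3.
\end{proof}

\subsection{Merging a Pair}

\begin{lemma}\label{lem:merge}
Let $R\ge1$ and $w=Rr$, and assume that $2r\log q\le w$ and $t\ge7w$. Let $W,B_a,B_b$ be disjoint sets of variables with $|W|=w$ and $|B_a|,|B_b|\ge R(p+t)+2t$. Suppose that $a$ ignores $B_a$ and $b$ ignores $B_b$. Then $ab$ is a sum of at most $(R+3)q^{2r}$ terms, each of one of two kinds:
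\begin{enumerate}
\item $g\circ\pi$, where $g$ ignores $t$ variables of $B_a$, and $\pi$ is a permutation that reads and changes only variables of $B_a\cup B_b$;
\item $a'b'$, where $a'$ ignores $W$ and $b'$ ignores $t$ variables of $B_b$.
\end{enumerate}
The terms can be computed with $2^{m-w}\poly(m)$ operations.
\end{lemma}

\begin{proof}
Inside $B_a$, choose disjoint sets $Y_1,\ldots,Y_R$ of size $p$, sets $Z_1,\ldots,Z_R$ of size $t$, and a set $B'_a$ of size $2t$. Inside $B_b$, choose disjoint sets $X_1,\ldots,X_R$ of size $p$ and a set $B_b'$ of size $2t$. Start from
\[
ab=\sum_{e\in\{0,1\}^w}a_eb_e,\qquad a_e=a|_{W=e},\qquad b_e=[W=e]\cdot b.
\]
The $a_e$ ignore $W\cup B_a$, and the $b_e$ ignore $B_b$.

For $i=1,\ldots,R$, apply Lemma~\ref{lem:short} with $(X_i,Y_i,Z_i)$ to the current inner product. Set aside the $q^{2r}$ terms of the first kind, and continue with the shorter inner product. By item 2 of that lemma, the left factors still ignore $W$, $B'_a$ and all later $Y_{i'}$. The right factors still ignore $B'_b$ and all later $X_{i'}$. So every round is legal, and the final products are of the second kind.

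After $i$ rounds the length is at most $2^{w-ir}+2q^{2r}$. After $R$ rounds it is at most $3q^{2r}$, which gives the number of terms. The length is always at most $3\cdot2^w$, and $q^{5r}\le2^{2.5w}$. So each round costs $2^{m-t+3.5w}\poly(m)\le2^{m-w}\poly(m)$ operations. The preprocessing also fits, since $10rq\le p\le m-w$.
\end{proof}

\subsection{The Counting Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $\ell=\lceil\log h\rceil$ and $\mu=64(1+\ell)^2$, so that $E_{64}(h)=2^\mu$. Let $r=\lfloor s/2^\mu\rfloor$. If $r=0$, use exhaustive search. Otherwise set
\[
R=6h\mu,\qquad w=Rr,\qquad\Gamma=\text{the least power of two that is at least }2^{16}R\mu.
\]
Then $\Gamma\le2^{20}h\mu^2\le2^{32+5\ell}$, and hence $\Gamma^{\ell+1}\le2^\mu$. For $0\le i\le\ell$, put $s_i=r\Gamma^{i+1}/64$. Note that $s_0\ge7w$ and $s_\ell+w\le s$.

We compute in the ring $\A=(\Z/3^m\Z)[\theta]/(\theta^{2^{\mu-1}}+1)$. Since $2^\mu\le m$, ring operations take time $\poly(m)$. For each power of two $q$ with $2\le q\le2^\mu$, the element $\omega=\theta^{2^\mu/q}$ satisfies $\omega^{q/2}=-1$. The answer lies in $[0,2^m]$, so it is determined by its image in $\A$.

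Choose a set $W\subseteq B_1$ of size $w$. Shrink every $B_i$ to size $s_\ell$, keeping it disjoint from $W$. An \emph{instance} asks for $\sum_zc(z)\prod_iu_i(z)$, where $c$ ignores $W$ and the $u_i$ ignore blocks that are disjoint from each other and from $W$. Initially $c=1$.

The algorithm runs in phases $i=\ell,\ldots,1$. At the start of phase $i$ there are at most $2^i$ factors besides $c$, and their blocks have size $s_i$. We pair them up. If one is left over, we shrink its block to size $s_{i-1}$.

We treat the pairs one after another, using Lemma~\ref{lem:merge} with $q=\Gamma^i$, for which $t=s_{i-1}$. Its hypotheses hold, because $2r\log q\le2r\mu\le w$, because $t\ge s_0\ge7w$, and because
\[
R(p+t)+2t\le2^{10}R\mu\cdot rq\le\Gamma t=s_i.
\]
Each term of the lemma gives a new instance in which the pair has become a single factor with a block of size $s_{i-1}$:
\begin{itemize}
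\item For a term $g\circ\pi$, substitute $\pi^{-1}(z)$ for $z$ in the sum. The pair is replaced by $g$. The permutation involves only the two blocks of the pair, so all other factors, including $c$, still ignore their blocks.
\item For a term $a'b'$, replace $c$ by $ca'$, which ignores $W$. The pair is replaced by $b'$.
\end{itemize}
The value of the old instance is the sum of the values of the new ones. Every table in a new instance has at most $2^{m-w}$ entries, so the instance can be written down in time $2^{m-w}\poly(m)$.

After the last phase, an instance consists of $c$ and one factor $u$ that ignores a block $B$ of size $s_0$. For each setting of the variables outside $W\cup B$, the sum over $W\cup B$ equals $(\sum_{B}c)(\sum_Wu)$. So this instance is also solved in time $2^{m-w}\poly(m)$.

Along each branch of the recursion there are $h-1$ merges. Each merge branches in at most $(R+3)2^{2r\mu}\le2^{3r\mu}$ ways. So there are at most $2^{3r\mu h}=2^{w/2}$ instances in all, and the total time is $2^{m-w/2}\poly(m)$. Since $w/2\ge r$, the theorem follows.
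\end{proof}

\begin{corollary}\label{cor:juntas}
Let $g_1,\ldots,g_H$ be Boolean circuits of size at most $2^\lambda$ on $m\ge4H\cdot E_{64}(H)$ variables, each reading at most $m/2$ of them. Then $\sum_x\prod_ig_i(x)$ can be computed in time
\[
2^{\,m+\lambda-m/(8H\cdot E_{64}(H))}\cdot\poly(m,\lambda).
\]
\end{corollary}

\begin{proof}
Let $s=\lfloor m/2H\rfloor$. Choose disjoint blocks of size $s$ greedily, the $i$-th among the variables that $g_i$ does not read. Tabulate the circuits and apply Theorem~\ref{thm:count}. The hypothesis on $m$ gives $\lfloor s/E_{64}(H)\rfloor\ge m/(8H\cdot E_{64}(H))$.
\end{proof}

\section{Main Result}\label{sec:main}

\begin{theorem}\label{thm:sums}
There is an absolute constant $C_0$ with the following property. Let $h=h(N)\ge1$ be an integer computable in time $\poly(N)$, with $E_{C_0}(h)\le\sqrt N$ for all large $N$. Put $\lambda=\lfloor N/E_{C_0}(h)\rfloor$. Then there is $L\in\ENP$ such that, for infinitely many $N$, neither $L_N$ nor its complement is represented by an $(h,\lambda)$-sum.
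\end{theorem}

\begin{proof}
Take $U$ from Lemma~\ref{lem:hier} and its verifier from Lemma~\ref{lem:pcp}. Let $N=4n$ be large. Since $\lambda\ge\sqrt N-1$, every $\poly(N)$ factor is $2^{o(\lambda)}$. The constants in $O(\lambda)$ below do not depend on $C_0$.

\textbf{A graph for each candidate proof.}
Let $P$ be a circuit with $n_1$ inputs and size at most $2^{3\lambda}$. For a parameter $g\le2^N$, define a circuit $D_P$ on $m=n_1+O(\log g)$ inputs. It maps its input to a list of random strings by Lemma~\ref{lem:hit}. It outputs $1$ if the verifier, on input $1^n$ with proof $P$, rejects on some string in the list.

The circuit $D_P$ has size at most $2^{4\lambda}$. If $P$ computes a proof that is always accepted, then $D_P$ is identically $0$. If $1^n\notin U$, then $D_P(x)=1$ for at least a $1-1/g$ fraction of all $x$.

Apply Lemma~\ref{lem:is} to $D_P$ with $K=2\lambda+2$. We get a graph $G_P$ with at most $M=2^{c\lambda}$ vertices, where $c$ is an absolute integer constant that does not depend on $g$. Now fix $g=4M\cdot2^{2\lambda}$. Then $n\le m\le n+O(\lambda)$. For large $C_0$ we have $g\le2^N$ and $2+m+c\lambda\le N$.

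\textbf{The hard language.}
Suppose that $1^n\in U$, and let $\Pi_n$ be the lexicographically first proof that is always accepted. If $\Pi_n$ has a circuit of size at most $2^{3\lambda}$, let $P_n$ be the lexicographically first one. Let $I_n(x,v)=1$ if the vertex $v$ belongs to the independent set of $G_{P_n}$ that Lemma~\ref{lem:is} finds for $x$, and let $I_n(x,v)=0$ otherwise. Whenever $\Pi_n$ or $P_n$ does not exist, take the corresponding function to be $0$.

An input of length $N$ begins with two bits $\sigma,\tau$. If $\tau=0$, then $L$ outputs $\sigma\oplus\Pi_n(y)$, where $y$ consists of the next $n_1$ bits. If $\tau=1$, then $L$ outputs $\sigma\oplus I_n(x,v)$, where $(x,v)$ consists of the next $m+c\lambda$ bits. On small lengths, and on lengths not divisible by $4$, the language is empty. Prefix search with an $\mathsf{NP}$ oracle finds $\Pi_n$ and then $P_n$ in time $2^{O(N)}$. Hence $L\in\ENP$.

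Assume for contradiction that, for all large $N$, either $L_N$ or its complement is represented by an $(h,\lambda)$-sum. By fixing $\sigma$, $\tau$ and the unused bits, we get such sums for both $\Pi_n$ and $I_n$. Evaluating the first sum gives a circuit for $\Pi_n$ of size at most $2^{3\lambda}$. So $P_n$ exists whenever $1^n\in U$.

\textbf{A faster algorithm for $U$.}
On input $1^n$, guess a circuit $P$ of size at most $2^{3\lambda}$, and compute $G_P$, $\kappa$ and the sets $S_v$. Guess a signed sum $F(x,v)$ of the form allowed in an $(h,\lambda)$-sum on $N$ variables. Accept if all of the following hold:
\begin{align}
&\sum_xF(x,u)^2F(x,v)^2=0&&\text{for every edge }\{u,v\},\label{eq:t1}\\
&\sum_xF(x,v)^2\,[\ENC_i(x)\ne a]=0&&\text{for every }v\text{ and every }(i,a)\in S_v,\label{eq:t2}\\
&\sum_x\sum_vF(x,v)^2\ge\kappa\,2^m.\label{eq:t3}
\end{align}

\textbf{Completeness.}
If $1^n\in U$, guess $P=P_n$ and a sum $F$ that represents $I_n$. For every $x$, the vertices with $F(x,v)\ne0$ form an independent set of $\kappa$ unblocked vertices. Since $F$ takes integer values, all three tests pass.

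\textbf{Soundness.}
Suppose that $1^n\notin U$ and that \eqref{eq:t1} and \eqref{eq:t2} hold. All their summands are nonnegative. So for every $x$, the vertices with $F(x,v)\ne0$ are independent and unblocked. If $D_P(x)=1$, there are at most $\kappa/2^K$ of them. For the remaining inputs, a fraction of at most $1/g$, there are at most $M$. Since $F^2\le2^{2\lambda}$,
\[
\sum_x\sum_vF(x,v)^2\le2^m\cdot2^{2\lambda}\Big(\frac{\kappa}{2^K}+\frac Mg\Big)=2^m\Big(\frac\kappa4+\frac14\Big)<\kappa\,2^m.
\]
Thus \eqref{eq:t3} fails.

\textbf{Running time.}
Split $x$ into three nearly equal parts. The indicator in \eqref{eq:t2} is a sum of four products of three Boolean functions, one function for each part. Each circuit in $F$ reads at most $N/16\le m/2$ variables.

After expanding, the tests ask for $2^{O(\lambda)}$ sums over $x$. Each is the sum of a product of $H=4h+3$ circuits as in Corollary~\ref{cor:juntas}, padded with constants if necessary. We have $H\le E_3(h)$ and $E_{64}(H)\le E_{1024}(h)$, and $m\ge N/4$. So for $C_0\ge1032$ the corollary applies, and it saves at least $N/E_{1032}(h)$ in the exponent. The total time is
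\[
2^{\,n+O(\lambda)-N/E_{1032}(h)}.
\]
Since $\lambda\le2^{1032-C_0}\cdot N/E_{1032}(h)$, this is at most $2^{n-\lambda}$ when $C_0$ is a large enough constant. Hence $U\in\NTIME[2^n/n]$, which contradicts its choice.
\end{proof}

\subsection{Branching Program Lower Bounds}\label{sec:bp}

The next lemma is the decomposition of \cite{BRS93,BJS01}, in the form that we need.

\begin{lemma}\label{lem:decomp}
Let $N\ge32$ and $S\ge\log N$, and let $f$ be computed by a nondeterministic program of size at most $2^S$. Suppose that either
\begin{enumerate}
\item the program is $2^b$-way and has time at most $k\lceil N/b\rceil$, where $N/S\le b\le\min(S,N/32)$; or
\item the program is Boolean and read-$k$.
\end{enumerate}
Then $f$ is represented by a $(64k,O(kS))$-sum, which can be constructed in time $2^{O(kS)}$. If the program is deterministic, the sum can be taken equal to $f$.
\end{lemma}

\begin{proof}
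In both cases there are $2^{O(S)}$ distinct edges. So the existence of a consistent path between two nodes, within a given set of edges, has a circuit of size $2^{O(S)}$.

\textbf{Case 1.}
There are $n=\lceil N/b\rceil\le2S$ words. Put $d=\lfloor N/(16b)\rfloor\ge n/64$ and $h=64k$. An accepting path with at most $kn$ tests splits into $h$ segments with at most $d$ tests each.

Create one term for each sequence of nodes $v_0,\ldots,v_h$ leading from start to accept and each sequence of sets $Q_1,\ldots,Q_h$ of at most $d$ words. Its $j$-th factor says that some consistent path from $v_{j-1}$ to $v_j$ tests only words in $Q_j$. This factor reads at most $db\le N/16$ bits. There are at most $2^{h(S+n)}=2^{O(kS)}$ terms, and some term is $1$ exactly when $f(x)=1$.

For a deterministic program, change the $j$-th factor as follows. It now says that running $d$ steps from $v_{j-1}$, waiting at any sink reached, ends at $v_j$ and queries exactly the words in $Q_j$. This still depends only on those words, since the simulation can reject at the first query outside $Q_j$. Each accepted input now satisfies exactly one term.

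\textbf{Case 2.}
Let $X(u,v)$ be the set of variables tested on some path from $u$ to $v$. Call a sequence of edges $(w_1,u_1),\ldots,(w_l,u_l)$ a \emph{trace} if these edges lie in this order on a path from the start node $u_0$ to the accept node $w_{l+1}$, and
\[
|X(u_{j-1},w_j)|\le N/16\quad(1\le j\le l+1),\qquad|X(u_{j-1},u_j)|>N/16\quad(1\le j\le l).
\]
The set $X(u,v)$ can only grow as $v$ moves along a path. So every path from start to accept carries exactly one trace, obtained by cutting greedily.

No variable lies in more than $k$ of the sets $X(u_{j-1},u_j)$, for otherwise some path from start to accept would test it $k+1$ times. Hence $l<16k$, and there are $2^{O(kS)}$ traces.

The term of a trace has $l$ factors for the tests on its edges. It has $l+1$ further factors, saying that there are consistent paths from $u_{j-1}$ to $w_j$. Each factor reads at most $N/16$ variables, and there are at most $64k$ factors. The term is $1$ exactly when some consistent accepting path carries the trace. A deterministic program has at most one consistent accepting path, so in that case the sum of the terms equals $f$.
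\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, items 1 and 2]
Let $L$ be the language of Theorem~\ref{thm:sums} for $h=64k^2$. We have $E_{C_0}(h)\le E_{49C_0}(k)$, so that theorem applies when $C\ge49C_0$, and it gives $\lambda\ge N/(2E_{49C_0}(k))$. Put $S=N/E_C(k)$. Since $k^2\le E_2(k)$, choosing $C$ large makes
\begin{equation}\label{eq:slack}
k^2S/\lambda\quad\text{smaller than any prescribed absolute constant.}
\end{equation}
A program as in item 1 or item 2 satisfies the hypotheses of Lemma~\ref{lem:decomp}. It therefore gives an $(h,\lambda)$-sum representing $L_N$. This is impossible at the infinitely many lengths provided by Theorem~\ref{thm:sums}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sat}]
Apply Lemma~\ref{lem:decomp} with $S=N/E_C(k)$. Sum each term over all inputs by Corollary~\ref{cor:juntas}, with $m=N$ and $H=64k$. The time is $2^{N+O(kS)-N/E_{C'}(k)}$ for an absolute constant $C'$. For large $C$, this is $O(2^{N-S})$.
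\end{proof}

\section{Extension to Sparse Symmetric Functions}\label{sec:sparse}

A sparse symmetric gate is handled by the polynomial used in \cite{VW20}. Here the sparsity may grow with $N$, and the fan-in may be exponential.

\begin{proof}[Proof of Theorem~\ref{thm:main}, item 3]
Keep $L$, $h$, $\lambda$ and $S$ from the proof of items 1 and 2. Suppose that $L_N=\phi(f_1,\ldots,f_J)$, where $J\le2^S$ and each $f_j$ is computed by a deterministic program as in item 1 or item 2. Suppose that the symmetric function $\phi$ equals $1$ exactly on the Hamming weights in $V\subseteq\{0,\ldots,J\}$, where $|V|\le k$. Then
\[
F=\prod_{v\in V}\Big(\sum_{j=1}^Jf_j-v\Big)
\]
is nonzero exactly where $L_N$ is $0$.

By Lemma~\ref{lem:decomp}, each $f_j$ equals a $(64k,O(kS))$-sum. Write each integer $v$ as a sum of $v$ constant terms, and multiply out. This makes $F$ a $(64k^2,O(k^2S))$-sum, and by \eqref{eq:slack} it is an $(h,\lambda)$-sum. It represents the complement of $L_N$, which Theorem~\ref{thm:sums} excludes at the same lengths as before.
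\end{proof}

\end{document}
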